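\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sP}{\mathsf P}

\title{Universality classes of logarithmic superdiffusivity\\ for 2d Burgers systems and lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

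\begin{abstract}
The bulk diffusivity of a two-dimensional driven system is expected to grow like $(\log t)^{2/3}$ or like $(\log t)^{1/2}$, depending on its symmetries. For one conserved quantity the first law is now a theorem. We treat any number of conserved quantities, with arbitrary linear transport and at fixed coupling. For all systems of stochastic Burgers equations with symmetric coefficients, and for multi-lane lattice gases with Bernoulli invariant measures, we determine the diffusivity in real time up to powers of $\log\log t$. The answer is the solution of an explicit delay equation. Solving it shows that the two known exponents are far from being the only ones. Systems with distinct velocities that are driven along one axis have precisely the exponents $0,1,\frac12,\frac34,\frac58,\dots$ and their limit $\frac23$. With two axes every exponent in $[0,1]$ occurs, and the exponent can vary continuously with the coupling constant. In the four-velocity lattice gas with collisions, the exponents of momentum and mass are $\frac23$ and $\frac49$.
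\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the system of equations
\begin{equation}\label{eq:formal}
\partial_tu=\tfrac12\Delta u+\sum_{i=1}^2\partial_i\big(A^iu+G^i(u,u)\big)+\nabla\cdot\xi
\end{equation}
for an $\mathbb R^n$-valued field on the plane. The $A^i$ are real symmetric matrices, and $G^i(u,u)_\alpha=\sum G^i_{\alpha\mu\nu}u_\mu u_\nu$ for fully symmetric real tensors $G^i$. The noise $\xi$ consists of $2n$ independent space-time white noises. These are the equations of nonlinear fluctuating hydrodynamics \cite{vBKS85,Spo14}, in which $A$ and $G$ are Taylor coefficients of the flux of $n$ conserved quantities. The symmetry assumptions make spatial white noise invariant.

For $n=1$, van Beijeren, Kutner and Spohn \cite{vBKS85} predicted that the diffusivity grows like $(\log t)^{2/3}$. Following \cite{LQSY04}, Yau \cite{Yau04} established this for the asymmetric exclusion process. De Gaspari and Haunschmid-Sibitz \cite{DGH24}, whose work is our starting point, did so for \eqref{eq:formal}. Both results concern Laplace transforms and have slowly diverging corrections. Sharp asymptotics and Gaussian scaling limits were then obtained by Cannizzaro, Moulard and Toninelli \cite{CMT25} for \eqref{eq:formal}, and by Moulard \cite{Mou26} for exclusion. The scaling limit was extended to other nonlinearities in \cite{CKM26}.

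A second law, $(\log t)^{1/2}$, goes back to the study of fluids \cite{WAG71}. It has been proved, with varying precision, for the anisotropic KPZ equation \cite{CET23} and for a diffusion in the curl of the free field \cite{CHT22,ABK24}. The resulting picture, described in \cite{TV12,DGH24}, has two classes of critical models, with exponents $\frac23$ and $\frac12$.

Much less is known about driven systems with several conservation laws. In dimension one, mode-coupling theory predicts that they have infinitely many dynamical exponents, given by ratios of Fibonacci numbers \cite{Spo14,PSSS15}. In dimension two, Landim, Ram\'irez and Yau \cite{LRY05} proved a lower bound $\log\log t$ for a lattice gas conserving mass and momentum, and suggested $(\log t)^{1/2}$ as the true rate.

Here we determine the growth of the diffusivity for every $n$, $A$ and $G$, and for the corresponding lattice gases. The matrices $A^1,A^2$ need not commute, so sound waves are included. As a consequence, we find a continuum of exponents in place of two.

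The results are stated in Subsection~\ref{se:results}. Section~\ref{se:prelim} describes the generator. In Section~\ref{se:chains} it is replaced by a hierarchical operator, whose resolvent is estimated in Section~\ref{se:iter}. The main theorem is proved in Section~\ref{se:main}, and the exponents are computed in Section~\ref{se:exp}. Appendix~\ref{ap} contains the additional estimates for lattice gases.

\subsection{Regularization, Green--Kubo formula and the flow}\label{se:results}

A \emph{current} is specified by a real $2\times n$ matrix $E$. Let $Q_E$ be the symmetric matrix with $u\cdot Q_Eu=\sum_{i,\alpha}E_{i\alpha}G^i(u,u)_\alpha$. For $k\in\mathbb R^2$ and $x\in\mathbb R^n$ we write $A(k)=k^1A^1+k^2A^2$ and $G(k)x=Q_{k\otimes x}$. We consider two families of stationary processes.

\emph{Burgers systems.} As in \cite{DGH24}, we work on a torus, here of side $N$, and replace $G^i(u,u)$ by $\Pi G^i(\Pi u,\Pi u)$, where $\Pi$ projects on the Fourier modes $|k|\le1$. The initial condition is mean-zero white noise. Set
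\[
W_E=\int{:}\Pi u\cdot Q_E\Pi u{:}\dd x .
\]

\emph{Lattice gases.} A configuration $\eta$ assigns $0$ or $1$ to each point $(x,\alpha)$ of $(\mathbb Z/N\mathbb Z)^2\times\{1,\dots,n\}$. Points in the same lane $\alpha$ exchange their values, with rates that are translation invariant, of finite range and independent of $N$. The rates may depend on all lanes. We assume that every nearest-neighbour exchange, or its reverse, has positive rate. We also assume that the Bernoulli product measure with some densities $\varrho_\alpha\in(0,1)$ is invariant for all large $N$, and we start from this measure.

Let $\sigma=(\eta-\varrho_\alpha)/\sqrt{\varrho_\alpha(1-\varrho_\alpha)}$, and let $J^i_\alpha$ be the instantaneous current of $\sigma$ at the origin, in lane $\alpha$ and direction $i$. Its mean under the product measure with $\mathbb E\sigma=u$ defines $A$ and $G$ through
\[
\mathbb E_u[J^i]=\text{const}-A^iu-G^i(u,u)+O(|u|^3).
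\]
The $A^i$ are symmetric, see Appendix~\ref{ap}. The $G^i$ need only be symmetric in their last two indices. Let $W_E$ be the sum of all translates of $-\sum E_{i\alpha}J^i_\alpha$, with the terms of degree $0$ and $1$ in $\sigma$ removed.

In both cases the bulk diffusivity is defined by the Green--Kubo formula
\begin{equation}\label{eq:GK}
D^N_E(t)=|E|^2+\frac1{tN^2}\,\mathbf E\Big(\int_0^tW_E(r)\dd r\Big)^2,
\end{equation}
in which $|E|^2$ stands for the microscopic diffusivity.

To describe the answer, let $\hat\theta=(\cos\theta,\sin\theta)$. By Rellich's theorem \cite[II.6]{Kato}, $A(\hat\theta)$ has a real orthonormal eigenbasis that is analytic in $\theta\in\mathbb R$. Grouping identical eigenvalue functions gives
\[
A(\hat\theta)=\sum_b\omega_b(\theta)P_b(\theta),
\]
with analytic orthogonal projections $P_b$ and distinct analytic functions $\omega_b$. The \emph{branch} $b$ is \emph{flat} if $\omega_b(\theta)=v\cdot\hat\theta$ for some $v\in\mathbb R^2$. Put $\kappa_{ab}=1$ if $a=b$ is flat, and $\kappa_{ab}=\frac12$ otherwise. For a positive operator $\gamma$ on the range of $P_b=P_b(\theta)$, let
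\[
\Lambda_b(\theta,\gamma;Q)=\frac4{\pi^2}\big\langle P_bQP_b,(\gamma\otimes1+1\otimes\gamma)^{-1}P_bQP_b\big\rangle ,
\]
where matrices are viewed as $2$-tensors.

\begin{definition}
The \emph{flow} consists of quadratic forms $\beta_b(s)$ and of symmetric operators $\gamma_a(s,\theta)$ on the range of $P_a(\theta)$, for $s\ge0$ and $\theta\in[0,\pi)$, such that
\begin{equation}\label{eq:flow}
\begin{split}
\beta_b(s)[Q]&=\int_0^s\!\int_0^\pi\Lambda_b\big(\theta,\gamma_b(r,\theta);Q\big)\dd\theta\dd r,\\
x\cdot\gamma_a(s,\theta)x&=|x|^2+\sum_b\beta_b(\kappa_{ab}s)[G(\hat\theta)x].
\end{split}
\end{equation}
We set $\mathsf D_E(s)=|E|^2+\sum_b\beta_b(s)[Q_E]$.
\end{definition}

One should think of $\gamma_a(s,\theta)$ as the diffusivity of branch $a$ at the wave vector $e^{-s}\hat\theta$. The flow exists and is unique by Lemma~\ref{le:flow}.

\begin{theorem}\label{th:main}
For every Burgers system and every lattice gas as above there is a constant $C$ such that, for all $E$ and $t\ge C$,
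\[
(\log\log t)^{-C}\,\mathsf D_E(\tfrac12\log t)\le\liminf_{N\to\infty}D^N_E(t)\le\limsup_{N\to\infty}D^N_E(t)\le(\log\log t)^{C}\,\mathsf D_E(\tfrac12\log t).
\]
\end{theorem}

We say that a component $y\in\mathbb R^n$ has \emph{exponent} $x$ if these bounds hold for $\sum_iD^N_{e_i\otimes y}(t)$ with $(\log t)^x$ in place of $\mathsf D_E$. A system has \emph{distinct velocities} if, in some orthonormal basis, $A^i=\operatorname{diag}(v^i_1,\dots,v^i_n)$ with distinct $v_a\in\mathbb R^2$. In that basis we put $g_{ab}=(G^1_{abb},G^2_{abb})$.

\begin{theorem}\label{th:exp}
\begin{enumerate}
\item[(i)] Suppose that the velocities are distinct and $G^2=0$. The exponents of the components are the unique solution of
\[
x_a=\max\{1-\tfrac12x_b:\ g_{ab}\ne0\},\qquad\max\emptyset=0 .
\]
The values that occur are exactly $\frac23$ and $\frac23\big(1-(-\frac12)^k\big)$, $k\ge0$.
\item[(ii)] Suppose that the velocities are distinct, $n\ge2$, and for each $a$ the vectors $g_{ab}$ are pairwise linearly independent. Then all exponents are $\frac12$. The momentum $v$ also has exponent $\frac12$ in the compressible fluid $u=(\varrho,v)\in\mathbb R\times\mathbb R^2$, with $A(k)u=(k\cdot v,\varrho k)$ and $u\cdot G^i(u,u)=v^i|v|^2$.
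\item[(iii)] Let $n=4$, with distinct velocities and $\mathfrak w>0$. Let $g_{a3}=\mathfrak we_1$, $g_{a4}=\mathfrak we_2$ for $a=1,2$, let $g_{a1}=e_1$, $g_{a2}=e_2$ for $a=3,4$, and let all other $g_{ab}$ vanish. The exponents are $x,x,1-x,1-x$, where $x\in(0,1)$ solves
\[
\mathfrak w^2=2^{2x-1}\frac x{1-x}.
\]
\end{enumerate}
Every exponent in $[0,1]$ occurs both in a Burgers system and in a lattice gas.
\end{theorem}

The sequence in (i) appears in \cite{DGH24} as the list of exponents of successive truncations of the generator. Each of its terms turns out to be the true exponent of a system, so the sequence is a two-dimensional counterpart of the Fibonacci family.

The new exponents are not confined to specially built examples. The \emph{four-velocity gas} has one lane for each $v\in\{\pm e_1,\pm e_2\}$, at density $\frac12$. A particle in lane $v$ jumps to an empty neighbour in direction $e$ at rate $1+\frac12v\cdot e$. In addition there are collisions: a site occupied by exactly the velocities $\pm e_1$ changes to exactly $\pm e_2$, and conversely, at rate $1$. This is a gas of the kind considered in \cite{LRY05}.

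\begin{theorem}\label{th:gas}
In the four-velocity gas, the momentum has exponent $\frac23$ and the mass has exponent $\frac49$.
\end{theorem}

We do not prove sharp constants or scaling limits, and for $n=1$ the results of \cite{CMT25,Mou26} are more precise than ours. In that case \eqref{eq:flow} is the flow equation of \cite{CMT25}. In general it is a form of self-consistent mode coupling. The mechanism behind (iii) resembles the ``weak dynamic scaling'' of critical dynamics \cite{DP78}.

\subsection{Sketch of the main proof}

The diffusivity is governed by $\langle W_E,(\lambda-\cL)^{-1}W_E\rangle$, where $\cL$ is the generator. This quantity is stable in the following sense. If the antisymmetric part of $\cL$ is changed by an operator of norm $z$ from $H_1$ to $H_{-1}$, then it changes by at most a factor of order $1+z^2$. This follows from the usual variational formulas \cite{LQSY04,KLO12}.

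We use this freedom to discard almost all of the nonlinearity. What remains splits one of the two particles of highest momentum into a resonant pair of much higher momentum. Non-resonant terms are not small, but a change of test function cancels them against the transport term. The remaining operator can be inverted exactly, and the result is \eqref{eq:flow} with a small part of the domain of integration removed.

The restriction to separated momenta is an idea of \cite{Yau04,CMT25}. Measuring errors against the full Laplacian is taken from \cite{DGH24}. In our argument the error is paid once, rather than at each level of an iteration. This matters because, by Theorem~\ref{th:exp}(iii), changing the couplings in \eqref{eq:flow} by constant factors can change the exponents.

\section{Preliminaries}\label{se:prelim}

\subsection{Notation}

The Laplace variable $\lambda$ is small, and $L=\frac12|\log\lambda|$. Constants $C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on the model. For translation invariant random variables we set $\langle f,g\rangle=N^{-2}\mathbb E[\bar fg]$. The symbol $\int\dd k$ means $N^{-2}\sum_{k\in(2\pi/N)\mathbb Z^2}$. For $N=\infty$ it means Lebesgue measure divided by $4\pi^2$.

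\subsection{Chaos decomposition and the generator}

Consider a Burgers system. The modes $0<|k|\le1$ form a finite-dimensional diffusion. The drift coming from $A$ and $G$ is divergence free and preserves $\int|u|^2$. Hence the diffusion does not explode, white noise is invariant, and this drift is antisymmetric.

A translation invariant element of the $m$-th Wiener chaos is given by a symmetric kernel $f(k_1,\dots,k_m)\in(\mathbb C^n)^{\otimes m}$ on $\{\sum k_j=0\}$, with
\[
\|f\|^2=\frac1{m!}\int|f|^2\dd k_1\cdots\dd k_{m-1}.
\]
Only degrees $m\ge2$ will be needed. The computation recalled in \cite[Section 2]{DGH24} applies to each component and gives
\[
\lambda-\cL=S-\cB,\qquad\cB=\cT+\cA,\qquad\cA=\cA_+-\cA_+^*,
\]
where
\begin{gather*}
S=\lambda+\tfrac12\sum_j|k_j|^2,\qquad\cT=\ii\sum_jA(k_j),\\
\cA_+f(k_1,\dots,k_{m+1})=2\ii\sum_{j<j'}\mathbf 1_{\{|k_j|,|k_{j'}|,|k_j+k_{j'}|\le1\}}\,G(k_j+k_{j'})f(k_j+k_{j'},\dots).
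\end{gather*}
Here $A(k_j)$ acts on the $j$-th tensor factor, and $G$ maps the factor of $k_j+k_{j'}$ to the factors $j$ and $j'$. The operator $\cA_+^*$ vanishes in degree $2$. The kernel of $W_E$ is $W=2Q_E\mathbf 1_{\{|k|\le1\}}$. We write $\|f\|_{\pm1}=\|S^{\pm1/2}f\|$. These definitions make sense for $N=\infty$ and for the coefficients of a lattice gas. \emph{Up to and including Proposition~\ref{pr:test} we take $N=\infty$.}

Write $k\ne0$ as $k=\pm|k|\hat\theta$ with $\theta=\theta(k)\in[0,\pi)$. Set $\omega_b(k)=\pm|k|\omega_b(\theta)$, which is an odd function of $k$. We express the tensor factor of a momentum $k$ in the analytic eigenbasis at $\theta(k)$. A \emph{state} $X$ is a finite set of particles $(k,b)$ with total momentum zero. A kernel assigns to $X$ a vector in $\bigotimes_{(k,b)\in X}\mathbb C^{\operatorname{rank}P_b}$, and $\cT$ is multiplication by $\ii\Omega$, where
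\[
\Omega(X)=\sum_{(k,b)\in X}\omega_b(k).
\]

A \emph{splitting} turns a parent $X$ into a child $X'$ by replacing a particle $(r,a)$ with $(\frac r2+\rho,b)$ and $(\frac r2-\rho,c)$. A \emph{vertex} $U$ assigns to each splitting a linear map between the corresponding tensor factors, symmetrically in the two new particles. Define $\cA[U]f(X')=\sum Uf(X)$, where the sum runs over the splittings with child $X'$. Its adjoint is
\begin{equation}\label{eq:adj}
\cA[U]^*g(X)=\sum_{(r,a)\in X}\frac12\sum_{b,c}\int U^*g(X')\dd\rho .
\end{equation}
Thus $\cA_+=\cA[V]$ for a vertex with $|V|\lesssim|r|$. The \emph{weight} of $U$ is
\[
\operatorname{wt}(U)=\sup_X\frac1{S(X)}\sum_{(r,a)\in X}\sum_{b,c}\int\frac{|U|^2}{S(X')}\dd\rho .
\]

\begin{lemma}\label{le:weight}
If $f$ has degree at most $m$, then
\[
\|\cA[U]f\|_{-1}^2+\|\cA[U]^*f\|_{-1}^2\lesssim m^2\operatorname{wt}(U)\|f\|_1^2 .
\]
In particular $\|\cA f\|_{-1}\lesssim m\sqrt L\,\|f\|_1$.
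\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz to the $O(m^2)$ terms of $\cA[U]f(X')$, and change variables from the child to the parent and $\rho$. The bound for the adjoint follows by duality. Finally $\operatorname{wt}(V)\lesssim L$, since $S(X')\ge\lambda+|\rho|^2$ and $\sum|r|^2\le2S(X)$.
\end{proof}

\subsection{The flow}

Write \eqref{eq:flow} as $\gamma=\Phi\gamma$. The form $\Lambda_b$ is decreasing in $\gamma$ and homogeneous of degree $-1$. Hence $\Phi$ reverses order, and $\Phi(z\gamma)-1=z^{-1}(\Phi\gamma-1)$.

\begin{lemma}\label{le:flow}
The flow exists and is unique. The functions $s\mapsto\beta_b(s)[Q]$ are nondecreasing and concave, with derivative $O(|Q|^2)$. Moreover, let $\gamma^-\le\gamma^+$ be locally bounded families, bounded below by a positive constant. If $\gamma^-\le\Phi\gamma^+$ and $\Phi\gamma^-\le\gamma^+$, then $\gamma^-\le\gamma\le\gamma^+$.
\end{lemma}

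\begin{proof}
We have $\Phi\gamma\ge1$, and $\Lambda_b$ is bounded and Lipschitz on $\{\gamma\ge1\}$. So \eqref{eq:flow} is a Volterra equation whose Picard iterates converge to the unique solution. As $\gamma$ increases with $s$, the derivative $\dot\beta_b$ decreases. Under the last hypothesis, $\Phi$ maps the order interval $[\gamma^-,\gamma^+]$ into itself, so the interval contains the limit of the iterates.
\end{proof}

\section{Hierarchical Resolvent Equation}\label{se:chains}

We first remove a few directions. The gradient of $\omega_b(k)$ is $v_b(\theta)=\omega_b(\theta)\hat\theta+\omega_b'(\theta)\hat\theta^\perp$, where $\theta=\theta(k)$. Let
\[
\psi_{ab}(\theta,\theta')=\hat\theta\cdot v_b(\theta')-\omega_a(\theta).
\]
If $\psi_{ab}\equiv0$, then $v_b$ is constant and $\omega_a(\theta)=\hat\theta\cdot v_b=\omega_b(\theta)$, so that $\kappa_{ab}=1$.

A real analytic function $\psi\not\equiv0$ satisfies $|\{|\psi|<\epsilon\}|\le C\epsilon^{1/C}$ on compact sets, by the Weierstrass preparation theorem. Take $\epsilon=L^{-q}$ with a large constant $q$. By Markov's inequality there is a set $\cZ\subset[0,\pi)$ of measure $O(1/L)$ such that every $\theta\notin\cZ$ satisfies:
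\begin{itemize}
\item[(Z1)] $1/L\le\theta\le\pi-1/L$;
\item[(Z2)] $|\omega_b(\theta)-\omega_c(\theta)|\ge\epsilon$ for $b\ne c$;
\item[(Z3)] $|\{\theta'\in[0,\pi):|\psi_{ab}(\theta,\theta')|<\epsilon\}|\le1/L$ whenever $\kappa_{ab}=\frac12$.
\end{itemize}
Set $K=L^3/\epsilon$, so that $\log K\asymp\log L$. Fix an integer $M$, of either parity, with $L^2\le2^{M-1}\le4L^2$.

\begin{definition}
A \emph{chain} of depth $j\le M$ is a sequence $(\rho_1,b_1),\dots,(\rho_j,b_j)$ for which $s_i=-\log|\rho_i|$ and $\theta_i=\theta(\rho_i)$ satisfy
\[
\theta_i\notin\cZ,\qquad\log K\le s_i\le L,\qquad s_{i+1}\le\kappa_{b_ib_{i+1}}s_i-\log K .
\]
Let $r_0=0$, $r_i=\frac12r_{i-1}+\rho_i$ and $r_i'=\frac12r_{i-1}-\rho_i$. The associated \emph{chain state} consists of the particles $(r_1',b_1),\dots,(r_j',b_j),(r_j,b_j)$. The last two form its \emph{top pair}. A \emph{chain splitting} is a splitting of $r_j$ that prolongs the chain by one step.
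\end{definition}

We have $|\rho_{i+1}|\ge K|\rho_i|$ and $|r_i-\rho_i|\le|\rho_i|/K$. The top pair therefore consists of the two largest momenta. It follows that a state determines its chain up to the sign of $\rho_j$, and that a chain state of depth at least $2$ is the child of exactly one chain splitting. Either top particle can play the role of $r_j$. By (Z1), a relative change $O(1/K)$ of $\pm\rho_i$ changes its angle by $O(1/K)$ and does not meet the discontinuity of $\theta(\cdot)$.

\begin{lemma}\label{le:res}
On a chain state of depth $j$ we have $|\rho_j|^2\le S\le3|\rho_j|^2$ and $|\Omega|\lesssim|\rho_j|^2$.
\end{lemma}

\begin{proof}
The first claim follows from $\lambda\le|\rho_j|^2$ and the geometric growth of the momenta. For $j=1$ we have $\Omega=0$. A step with $\kappa=1$ stays in one flat branch and leaves $\Omega$ unchanged. After a step with $\kappa=\frac12$, the oddness of $\omega_{b_j}$ gives $|\Omega|\lesssim|\rho_{j-1}|\le|\rho_j|^2$.
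\end{proof}

On a chain splitting from depth $j$, let $V^\sharp$ be the block of $2\ii G(\rho_j)$ from $b_j$ to $(b_{j+1},b_{j+1})$, in the eigenbases at $\theta_j$ and $\theta_{j+1}$. On other splittings let $V^\sharp=0$. The eigenvectors are Lipschitz, so
\begin{equation}\label{eq:vertex}
|V-V^\sharp|\lesssim|\rho_j|/K\qquad\text{on chain splittings.}
\end{equation}
The hierarchical operator is $\cC=\cC_+-\cC_+^*$, with $\cC_+=\cA[V^\sharp]$. A state is \emph{off-resonant} if $|\Omega|\ge L^2S$, and $\sP$ denotes the restriction to such states. Chain states are not off-resonant.

\begin{lemma}\label{le:rem}
If $F$ is supported on chain states, then
\[
\|(1-\sP)\cA F-\cC F\|_{-1}^2\lesssim(\log L)^3\|F\|_1^2 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{le:weight} and $M\lesssim\log L$, it is enough to show that the vertices involved have weight $O(\log L)$. The error \eqref{eq:vertex} has weight $O(L/K^2)$. It remains to treat the splittings that are not chain splittings.

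\emph{Step 1: the operator $\cA_+$.} The parent is a chain state of depth $j$, and the child is not off-resonant. The particles outside the top pair have $\sum|r|^2\lesssim S(X)/K^2$, so splitting them has weight $O(L/K^2)$.

Suppose that $(r,a)=(r_j,b_j)$ splits, and put $s=-\log|\rho|$ and $\theta=\theta(\rho)$. We have $S(X')\asymp|\rho|^2+|\rho_j|^2$ and $\dd\rho/|\rho|^2\asymp\dd s\dd\theta$. Using (Z3), the following regions therefore have total weight $O(\log L)$:
\begin{gather*}
|\rho|\le K|\rho_j|,\qquad s\le\log K,\qquad|s-\tfrac12s_j|\le\log K,\\
\theta\in\cZ,\qquad\kappa_{ab}=\tfrac12\ \text{ and }\ |\psi_{ab}(\theta_j,\theta)|<\epsilon .
\end{gather*}
We show that outside them the splitting is a chain splitting or the child is off-resonant. By Lemma~\ref{le:res},
\[
\Omega(X')=\omega_b(\rho+\tfrac r2)-\omega_c(\rho-\tfrac r2)-\omega_a(r)+O(|\rho_j|^2).
\]
If $b\ne c$, then (Z2) gives $|\Omega(X')|\ge(\epsilon-C/K)|\rho|$, whereas $S(X')\lesssim|\rho|/K$. Since $\epsilon K=L^3$, the child is off-resonant.

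If $b=c$, we have a chain splitting unless $\kappa_{ab}=\frac12$ and $s>\frac12s_j+\log K$. In the latter case $S(X')\lesssim|\rho_j|/K^2$. Taylor's formula at $\rho$ gives
\[
|\Omega(X')|=|\rho_j|\,|\psi_{ab}(\theta_j,\theta)|+O(|\rho_j|/K)\ge\tfrac12\epsilon|\rho_j| ,
\]
so the child is again off-resonant.

\emph{Step 2: the operator $\cA_+^*$.} Now the child is a chain state, and the parent is not off-resonant. Suppose first that the new pair is the top pair. Then the parent is a chain state of some depth $j$, except that the branch $a$ of $r_j$ is arbitrary. If $a\ne b_j$, then (Z2) and Lemma~\ref{le:res} give $|\Omega(X)|\ge\frac12\epsilon|\rho_j|$, while $S(X)\le3|\rho_j|/K$. This is excluded, so we have a chain splitting.

If the new pair is not the top pair, then a top particle of the child belongs to the parent. Hence $|\rho|^2\lesssim S(X)\lesssim S(X')$, and the weight is $O(1)$.
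\end{proof}

The off-resonant part is cancelled by the transport term.

\begin{proposition}\label{pr:replace}
For $F$ supported on chain states, let $\tilde F=F-\cT^{-1}\sP\cA F$. Then
\[
\|\tilde F-F\|_1\le L^{-1}\|F\|_1,\qquad\|\cB\tilde F-\cC F\|_{-1}^2\lesssim(\log L)^3\|F\|_1^2 .
\]
\end{proposition}

\begin{proof}
By definition of $\sP$,
\begin{equation}\label{eq:Tinv}
\|\cT^{-1}\sP f\|_1\le L^{-2}\|f\|_{-1}.
\end{equation}
With Lemma~\ref{le:weight} this gives the first bound. For the second, write
\[
\cB\tilde F=\cT F+(1-\sP)\cA F+\cA(\tilde F-F),
\]
and apply Lemmas~\ref{le:res}, \ref{le:rem} and \ref{le:weight} to the three terms.
\end{proof}

Let $W^\sharp$ be the restriction of $W$ to chain states of depth $1$, and let $S^\sharp=|\rho_j|^2$ on chain states of depth $j$. We are led to the \emph{hierarchical resolvent equation}
\begin{equation}\label{eq:hier}
(S^\sharp-\cC)H=W^\sharp .
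\end{equation}

\section{Iterative Estimates}\label{se:iter}

Equation \eqref{eq:hier} can be solved exactly. Put $\gamma^{(0)}=1$ and, for $d\ge0$,
\begin{align*}
\beta_b^{(d)}(s)[Q]&=\int_{\log K\le r\le s}\int_{[0,\pi)\setminus\cZ}\Lambda_b\big(\theta,\gamma_b^{(d)}(r,\theta);Q\big)\dd\theta\dd r,\\
x\cdot\gamma_a^{(d+1)}(s,\theta)x&=|x|^2+\sum_b\beta_b^{(d)}(\kappa_{ab}s-\log K)[G(\hat\theta)x].
\end{align*}

\begin{lemma}\label{le:solve}
Equation \eqref{eq:hier} has a solution $H$ supported on chain states, and
\[
R^\sharp:=\langle W^\sharp,H\rangle=\langle H,S^\sharp H\rangle=\frac12\sum_b\beta_b^{(M-1)}(L)[Q_E].
\]
\end{lemma}

\begin{proof}
On chain states of depth $j$, let $\cM_j$ act on the top pair by
\[
\tfrac12|\rho_j|^2(\gamma\otimes1+1\otimes\gamma),\qquad\gamma=\gamma_{b_j}^{(M-j)}(s_j,\theta_j).
\]
Then $\cM_M=S^\sharp$. We claim that $\cM_j=S^\sharp+\cC_+^*\cM_{j+1}^{-1}\cC_+$ for $j<M$.

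A child has only one chain splitting, and $\cM_{j+1}$ acts only on the new pair. By \eqref{eq:adj}, the last term is therefore a sum of two multiplication operators, one for each top particle. Our measure $\dd\rho/|\rho|^2$ equals $\dd s\dd\theta/(2\pi^2)$ after summing over the two signs of $\rho$. Hence each of the two operators has the quadratic form
\[
x\longmapsto\tfrac12|\rho_j|^2\sum_b\beta_b^{(M-j-1)}(\kappa_{b_jb}s_j-\log K)[G(\hat\theta_j)x],
\]
which proves the claim.

It follows that $H=\sum_jH_j$, with $H_1=\cM_1^{-1}W^\sharp$ and $H_{j+1}=\cM_{j+1}^{-1}\cC_+H_j$, solves \eqref{eq:hier}. The same integration evaluates $\langle W^\sharp,H_1\rangle$. This equals $\langle H,S^\sharp H\rangle$ because $\cC$ is antisymmetric.
\end{proof}

\begin{proposition}[Iterative bounds]\label{pr:iter}
Let $Z=C\log L$ with $C$ large, and $w_d(s)=1+2^{-d}s^2$. For all $d\ge0$ and $s\le L$,
\begin{equation}\label{eq:iter}
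\frac{\gamma_a(s,\theta)}{Zw_d(s)}\le\gamma_a^{(d)}(s,\theta)\le Zw_d(s)\,\gamma_a(s,\theta).
\end{equation}
Consequently $Z^{-1}\mathsf D_E(L)\lesssim|E|^2+R^\sharp\lesssim Z\,\mathsf D_E(L)$.
\end{proposition}

\begin{proof}
For $d=0$ use $1\le\gamma\le1+Cs$. Assume \eqref{eq:iter} for $d$, and write $\beta=\beta_b(\cdot)[Q]$. Concavity gives $r\dot\beta(r)\le\beta(s)$ for $r\le s$. This and Cauchy--Schwarz yield
\[
\int_0^sw_d\,\dot\beta\le w_{d+1}(s)\beta(s),\qquad\int_0^s\frac{\dot\beta}{w_d}\ge\frac{\beta(s)}{w_{d+1}(s)}.
\]
Let $s'=s$ or $s'=s-\log K$. The part of $[0,s]\times[0,\pi)$ omitted in $\beta_b^{(d)}(s')$ has measure $O(\log L)$, and $\Lambda_b(\theta,\gamma_b;Q)\lesssim|Q|^2$. By monotonicity and homogeneity of $\Lambda_b$,
\begin{equation}\label{eq:beta}
\frac1Z\Big(\frac{\beta(s)}{w_{d+1}(s)}-C'|Q|^2\log L\Big)\le\beta_b^{(d)}(s')[Q]\le Zw_{d+1}(s)\beta(s),
\end{equation}
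with $C'$ independent of $Z$. Insert this into the definition of $\gamma^{(d+1)}$. The upper bound in \eqref{eq:iter} is immediate. In the lower bound, the negative terms add up to at most $\frac12|x|^2$ in absolute value if $C$ is large, so they are absorbed by the term $|x|^2$. This closes the induction. The last assertion follows in the same way from \eqref{eq:beta} with $d=M-1$, since $w_M(L)\le2$.
\end{proof}

\section{Proof of the main theorem}\label{se:main}

From now on $\fm$ denotes a quantity bounded by $(\log L)^C$, which may change from line to line.

\begin{proposition}\label{pr:test}
There are continuous kernels $f$ and $g$ of degree $O(\log L)$, supported where all $|k_j|\le1/L$, such that
\begin{gather*}
\|W+\cB f\|_{-1}+\|f\|_1\le\fm\,\mathsf D_E(L)^{1/2},\\
\|g\|_1+\|\cB g\|_{-1}\le1,\qquad\mathsf D_E(L)^{1/2}\le\fm\big(|E|+|\langle W,g\rangle|\big).
\end{gather*}
\end{proposition}

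\begin{proof}
Split $H=H_o+H_e$ according to the parity of the depth. The operator $\cC$ changes this parity, so \eqref{eq:hier} reads
\[
W^\sharp+\cC H_e=S^\sharp H_o,\qquad\cC H_o=S^\sharp H_e .
\]
By Lemmas~\ref{le:res} and \ref{le:solve}, $\|H\|_1^2+\|S^\sharp H\|_{-1}^2\lesssim R^\sharp$.

A two-particle state with $\log K\le-\log|\rho|\le L$ and $\theta(\rho)\notin\cZ$ is a chain state if its branches agree. Otherwise it is off-resonant by (Z2). Therefore
\[
\|(1-\sP)W-W^\sharp\|_{-1}^2\lesssim|E|^2\log L,\qquad\|W\|_{-1}^2\lesssim|E|^2L .
\]
Let $Y=\cT^{-1}\sP W$. By \eqref{eq:Tinv} and Lemma~\ref{le:weight}, $\|Y\|_1+\|\cA Y\|_{-1}\lesssim|E|$. For $f=\tilde H_e-Y$ we have
\[
W+\cB f=S^\sharp H_o+\big((1-\sP)W-W^\sharp\big)+(\cB\tilde H_e-\cC H_e)-\cA Y .
\]
The bound for $f$ now follows from Propositions~\ref{pr:replace} and \ref{pr:iter}.

Similarly $\|\tilde H_o\|_1+\|\cB\tilde H_o\|_{-1}\le\fm\sqrt{R^\sharp}$, and
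\[
|\langle W,\tilde H_o\rangle-R^\sharp|\le\|W\|_{-1}\|\tilde H_o-H_o\|_1\le|E|\sqrt{R^\sharp}.
\]
Take $g=\tilde H_o/(\fm\sqrt{R^\sharp})$, or $g=0$ if $R^\sharp=0$, and use Proposition~\ref{pr:iter}.

On chain states all momenta are at most $2/K$. On off-resonant states with $m$ particles we have $L^2S\le|\Omega|\lesssim\sqrt{mS}$, so the momenta are $O(\sqrt m/L^2)$. Finally, for fixed $\lambda$ all our operators are bounded on kernels of bounded degree. We may therefore approximate $f$ and $g$ by kernels that are continuous in the original basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{Step 1: the resolvent.} Restrict $f$ and $g$ to the momenta of the torus. The quantities in Proposition~\ref{pr:test} become Riemann sums, which converge as $N\to\infty$. Let
\[
h=(\lambda-\cL)^{-1}W_E,\qquad h^*=(\lambda-\cL^*)^{-1}W_E,\qquad R(\lambda)=\langle W_E,h\rangle .
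\]
The form $\cE(\varphi)=\operatorname{Re}\langle\varphi,(\lambda-\cL)\varphi\rangle$ is the same for $\cL$ and $\cL^*$, and $\cE(h)=\cE(h^*)=R$. Also
\begin{equation}\label{eq:var}
\begin{split}
2R&=\langle h^*,W_E-(\lambda-\cL)f\rangle+\langle h,W_E+(\lambda-\cL^*)f\rangle,\\
\langle W_E,g\rangle&=\langle h^*,(\lambda-\cL)g\rangle .
\end{split}
\end{equation}
For a Burgers system $\cE=\|\cdot\|_1^2$, so \eqref{eq:var} gives
\[
\sqrt R\le\|W+\cB f\|_{-1}+\|f\|_1,\qquad|\langle W,g\rangle|\le\sqrt R\,\big(\|g\|_1+\|\cB g\|_{-1}\big).
\]
For a lattice gas, insert the functions $\iota f$ and $\iota g$ of Appendix~\ref{ap} into \eqref{eq:var}. Lemmas~\ref{le:ext} and \ref{le:latt} give the same two inequalities, up to a factor $\fm$ and an additive error $\fm|E|$. In both cases we conclude that, for $N$ large depending on $\lambda$ and $E$,
\begin{equation}\label{eq:laplace}
\fm^{-1}\mathsf D_E(L)\le|E|^2+R(\lambda)\le\fm\,\mathsf D_E(L).
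\end{equation}

\emph{Step 2: real time.} Let $\mathsf v(t)=N^{-2}\mathbf E(\int_0^tW_E)^2$, and first take $\lambda=1/t$. As in \cite{QV08}, Dynkin's formula writes $\int_0^rW_E$ as $h(0)-h(r)+\lambda\int_0^rh$ plus a martingale of variance at most $2rRN^2$. Since $\lambda\|h\|^2\le R$, we get
\[
\mathsf v(r)\le20\,tR(1/t)\qquad\text{for }r\le t.
\]
Together with \eqref{eq:laplace}, this is the upper bound.

By stationarity $\sqrt{\mathsf v}$ is subadditive. Hence $\mathsf v(r)\le2(r/t)^2\mathsf v(t)+40\,tR(1/t)$ for all $r$. Insert this into $2R(\lambda)=\lambda^2\int_0^\infty e^{-\lambda r}\mathsf v(r)\dd r$ with $\lambda=1/(\zeta t)$, to obtain
\[
R\big(1/(\zeta t)\big)\le2\zeta\,\mathsf v(t)/t+20R(1/t)/\zeta .
\]
Choose $\fm$ so that \eqref{eq:laplace} holds for $t^{-2}\le\lambda\le t^{-1}$, and take $\zeta=40\fm^2$. Since $\mathsf D_E$ is nondecreasing, we find $\mathsf D_E(\frac12\log t)\le4\fm\zeta\,D_E^N(t)$ for large $N$.
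\end{proof}

\section{Computation of the exponents}\label{se:exp}

We write $\langle s\rangle=1+s$, and $z$ is a large constant.

\begin{proof}[Proof of Theorem~\ref{th:exp}]
With distinct velocities, each component is a flat branch. The flow becomes $\gamma_a=\hat\theta\cdot\mathsf M_a\hat\theta$, where
\begin{equation}\label{eq:diag}
\mathsf M_a(s)=I+\sum_bg_{ab}g_{ab}^{\mathsf T}\,y_b(\kappa_{ab}s),\qquad y_b(s)=\frac2\pi\int_0^s\frac{\dd r}{\sqrt{\det\mathsf M_b(r)}} .
\end{equation}
By concavity $y_b(s/2)\asymp y_b(s)$. So the sum of $\mathsf D_E$ over the two currents of component $a$ is comparable to $\operatorname{tr}\mathsf M_a$.

(i) The equation for $(x_a)$ is a contraction on $[0,1]^n$, so it has a unique solution. Here $\gamma_a=1+d_a\cos^2\theta$, and $\Phi$ maps $(d_a)$ to
\[
\frac2\pi\sum_b|g_{ab}|^2\int_0^{\kappa_{ab}s}(1+d_b)^{-1/2}\dd r .
\]
Take $d_a^+=z\langle s\rangle^{x_a}$ and $1+d_a^-=\max(1,z^{-1}\langle s\rangle^{x_a})$. The image of $d^-$ is at most $Cz^{1/2}\langle s\rangle^{x_a}$. Wherever $d_a^->0$, the image of $d^+$ is at least $C^{-1}z^{-1/2}\langle s\rangle^{x_a}$. Lemma~\ref{le:flow} gives $1+d_a\asymp\langle s\rangle^{x_a}$.

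Starting from $a$, pass repeatedly to a maximizing index $b$. If the path enters a cycle, then $x_a=\frac23$. Otherwise it stops after $k$ steps at an index with exponent $0$, and $x_a=\frac23(1-(-\frac12)^k)$. The first value occurs for $n=1$. The others occur when only the $g_{a+1,a}$ are nonzero.

(ii) By the Cauchy--Binet formula, $\det\mathsf M_a\asymp\sum_{b<c}(1+y_b)(1+y_c)$ for every $a$. Thus all $\dot y_b$ are comparable, and hence so are all $y_b$. It follows that $(1+y_b)\dot y_b\asymp1$, so $1+y_b\asymp\langle s\rangle^{1/2}$.

The fluid has the eigenvectors $(0,\hat\theta^\perp)$ and $(\pm1,\hat\theta)/\sqrt2$. Let $x$ be the momentum part of an eigenvector at $\theta$, and $x'$ that of an eigenvector at $\theta'$. Their coupling in \eqref{eq:flow} is proportional to $(\hat\theta\cdot x)|x'|^2+2(\hat\theta\cdot x')(x\cdot x')$. This is a $\pi$-periodic function of $\theta'-\theta$, and it is not identically zero. Hence the flow is independent of $\theta$ and reads
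\[
\gamma_a(s)=1+\sum_bc_{ab}\int_0^{\kappa_{ab}s}\gamma_b^{-1},\qquad c_{ab}>0 .
\]
All $\gamma_a$ are comparable to $y=1+\sum_b\int_0^s\gamma_b^{-1}$, and again $y\dot y\asymp1$.

(iii) The solution of \eqref{eq:diag} is $\mathsf M_1=\mathsf M_2=d\,I$ and $\mathsf M_3=\mathsf M_4=\tilde d\,I$, where
\[
d(s)=1+\frac{2\mathfrak w^2}\pi\int_0^{s/2}\frac{\dd r}{\tilde d(r)},\qquad\tilde d(s)=1+\frac2\pi\int_0^{s/2}\frac{\dd r}{d(r)} .
\]
By the choice of $x$, the functions $p=s^x$ and $\tilde p=\frac{2^x}{\pi(1-x)}s^{1-x}$ solve this system without its constant terms. Let $\bar\gamma=(\max(p,d_*),\max(\tilde p,d_*))$ for a constant $d_*$. The first component of $\Phi\bar\gamma$ is $1+p-\delta$, where
\[
\delta(s)=\frac{2\mathfrak w^2}\pi\int_0^{s/2}\Big(\frac1{\tilde p}-\frac1{d_*}\Big)_+\dd r .
\]
The function $\delta$ is bounded and nondecreasing, and it converges pointwise to $p$ as $d_*\to\infty$. For large $d_*$ we thus have $\delta\ge1$ wherever $p\ge d_*-1$. The second component is treated in the same way, and therefore
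\[
\Phi\bar\gamma\le\bar\gamma\le\Phi\bar\gamma+C .
\]
By homogeneity, $\gamma^\pm=z^{\pm1}\bar\gamma$ satisfy the hypothesis of Lemma~\ref{le:flow} for $z\ge C+1$. So $d\asymp\langle s\rangle^x$ and $\tilde d\asymp\langle s\rangle^{1-x}$.

\emph{Realization.} Any family $(g_{ab})$ comes from fully symmetric tensors, and $x$ in (iii) ranges over $(0,1)$. It remains to build a lattice gas with given symmetric $A$ and $G$. Take all densities equal to $\frac12$, and let $\Psi^i(u)=\frac12u\cdot A^iu+\frac13u\cdot G^i(u,u)$. Form a local function $\varphi^i$ by replacing the $j$-th factor $u_\alpha$ of each monomial of $\Psi^i$ with $\sigma_{3je_i,\alpha}$. Let $\tau_x$ denote translation. Shifting the factors one at a time gives
\[
0=\sum_x\tau_x(\tau_{e_i}\varphi^i-\varphi^i)=\sum_{x,\alpha}(\sigma_{x+e_i,\alpha}-\sigma_{x,\alpha})\,\tau_x\varphi^i_\alpha,
\]
where $\varphi^i_\alpha$ does not depend on the sites $0$ and $e_i$, and $\mathbb E_u\varphi^i_\alpha=\partial_\alpha\Psi^i(u)$. Exchange $(x,\alpha)$ and $(x+e_i,\alpha)$ at rate
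\[
z+\tfrac12(\sigma_{x+e_i,\alpha}-\sigma_{x,\alpha})\,\tau_x\varphi^i_\alpha .
\]
The identity above says that the uniform measure is invariant. The mean current is $-(1-u_\alpha^2)\partial_\alpha\Psi^i(u)$, which has the required expansion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gas}]
Without collisions the mean current in lane $v$ is $\frac12(1-u_v^2)v$. The conserved subspace $\cU$ consists of the vectors $u_{\pm e_i}=\frac12m\pm p_i/\sqrt2$, and $(m,p_1,p_2)$ are orthonormal coordinates on it. By Lemma~\ref{le:coll}, Theorem~\ref{th:main} holds with the coefficients compressed to $\cU$. Thus $A=0$, and $2\sqrt2\,G(k)x$ is the quadratic form
\[
x_0\sum_ik^imp_i+\sum_ik^ix_i\big(p_i^2+\tfrac12m^2\big).
\]
For $\gamma=\operatorname{diag}(d_0,\,1+d\cos^2\theta,\,1+d\sin^2\theta)$ with $d_0\ge1$, integration over the angle gives
\[
x\cdot(\Phi\gamma)x=|x|^2+y_0x_0^2+y_1(x_1^2\cos^2\theta+x_2^2\sin^2\theta)+y_2(x_1\cos\theta+x_2\sin\theta)^2,
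\]
with
\[
\dot y_0\asymp\big(d_0(d_0+d)\big)^{-1/2},\qquad\dot y_1\asymp(1+d)^{-1/2},\qquad\dot y_2\asymp d_0^{-1}.
\]
Choose
\begin{align*}
d_0^+&=z^5\langle s\rangle^{4/9},&d^+&=z^4\langle s\rangle^{2/3},\\
d_0^-&=\max(1,z^{-5}\langle s\rangle^{4/9}),&1+d^-&=\max(1,z^{-4}\langle s\rangle^{2/3}).
\end{align*}
For $\gamma^-$ we find $y_0\lesssim z^{9/2}\langle s\rangle^{4/9}$ and $y_1\lesssim z^2\langle s\rangle^{2/3}$. Using $d_0^{-1}\le d_0^{-3/4}$, we also find $y_2\lesssim z^{15/4}\langle s\rangle^{2/3}$. Hence $\Phi\gamma^-\le\gamma^+$.

For $\gamma^+$ and $s\ge1$ we have $y_1\gtrsim z^{-2}\langle s\rangle^{2/3}$. Wherever $d_0^->1$ we have $d_0^+\le d^+$, so $y_0\ge s\dot y_0\gtrsim z^{-9/2}\langle s\rangle^{4/9}$. Hence $\Phi\gamma^+\ge\gamma^-$.

By Lemma~\ref{le:flow}, the flow lies between $\gamma^-$ and $\gamma^+$. The same integrals then give $\mathsf D_E\asymp\langle s\rangle^{4/9}$ for the mass currents, and $\mathsf D_E\asymp\langle s\rangle^{2/3}$ for the current of $p_i$ in direction $i$. For the two remaining currents $Q_E=0$.
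\end{proof}

\appendix
\section{Replacement Lemmas for lattice gases}\label{ap}

Here $N$ is large depending on $\lambda$, momenta are taken modulo $2\pi$, and all degrees are $O(\log L)$. The products $\sigma_I$, over sets $I$ of points $(x,\alpha)$, form an orthonormal basis, and we write $h=\sum h(I)\sigma_I$. We identify a kernel $F$ with its inverse Fourier transform, a symmetric translation invariant function of $m$ points, and set $\iota F=\sum_IF(I)\sigma_I$.

Our assumptions make the Dirichlet form comparable to that of symmetric simple exclusion:
\[
\cE(h)\asymp\lambda\|h\|^2+N^{-2}\sum_{I,e}|h(I^e)-h(I)|^2,
\]
where $I^e$ is $I$ after a nearest-neighbour exchange $e$. The squared norm $\|F\|_1^2$ is comparable to the same expression without exclusion. The first lemma is a version of the hard-core removal of \cite{LQSY04}.

\begin{lemma}\label{le:ext}
Let $m_0=O(\log L)$. For translation invariant $h$ there is a kernel $\bar h$ with $\|\bar h\|_1^2\le\fm\,\cE(h)$, such that $\iota\bar h=h$ in degrees $2,\dots,m_0$.
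\end{lemma}

\begin{proof}
Fix a degree $m$, and divide the torus by a grid into blocks with sides in $[m,2m]$. Group the $m$-tuples of points into classes, according to the block and lane of each entry. In each class at least half of the tuples occupy distinct sites. Let $h^\circ$ be constant on each class, equal to the average of $h$ over its tuples of distinct points.

The spectral gap of exclusion in a block is at least $C^{-1}m^{-2}$, see \cite{KL99}. Hence $\|h-\iota h^\circ\|^2\le\fm\,\cE(h)$ in degree $m$.

Next, consider two classes that differ by moving one entry to an adjacent block. Moving that entry to a uniformly chosen vacant point couples the two averages. Such a move is a product of $O(m)$ nearest-neighbour exchanges, and each bond is used by $m^{O(1)}$ pairs of endpoints. Jensen's inequality gives $\|h^\circ\|_1^2\le\fm\,\cE(h)$.

Let $\bar h$ equal $h$ on tuples of distinct points, and $h^\circ$ on the others. Since $S\lesssim m$, the claim follows.
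\end{proof}

Translation invariant functions of degree at most $1$ are conserved and orthogonal to $W_E$. For suitable $m_0$, we may therefore replace $h$ by $\iota\bar h$ in the pairings \eqref{eq:var}, and likewise $h^*$.

A \emph{contact} is a pair of entries of a tuple whose sites are within a fixed distance. Let $\chi_j$ be the indicator that there are at least $j$ contacts.

\begin{lemma}\label{le:contact}
Every kernel satisfies $\|\chi_1F\|\le\fm\sqrt L\,\|F\|_1$ and $\|\chi_2F\|\le\fm\|F\|_1$. If $F$ is supported on momenta at most $1/L$, then $\|\chi_1F\|\le\fm L^{-1}\|F\|$.
\end{lemma}

\begin{proof}
There are at most $\fm$ choices of the pairs and of their relative positions. Fixing one relative position amounts to integrating the Fourier kernel, times a phase, over one momentum $p$. Fixing two amounts to integrating over the momenta $p,p'$ of two different particles. Now use Cauchy--Schwarz and
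\[
\int\frac{\dd p}{\lambda+|p|^2}\lesssim L,\qquad\iint\frac{\dd p\dd p'}{\lambda+|p|^2+|p'|^2}\lesssim1,\qquad\int_{|p|\le1/L}\dd p\lesssim L^{-2}.\qedhere
\]
\end{proof}

The adjoint $\cL^*$ is a lattice gas in which each exchange has the rate of its reverse. Product measures are invariant under exchanges, so its coefficients are $-A$ and $-G$.

\begin{lemma}\label{le:latt}
Let $H$ and $F$ be kernels, with $F$ supported on momenta at most $1/L$. Then
\begin{align*}
|\langle\iota H,\cL\iota F\rangle-\langle H,\cB F\rangle|&\le\fm\|H\|_1\|F\|_1,\\
|\langle\iota H,W_E\rangle-\langle H,W\rangle|&\le\fm|E|\,\|H\|_1 .
\end{align*}
The first bound also holds for $\cL^*$ and $-\cB$.
\end{lemma}

\begin{proof}
Write $\cL=\sum_x\cL_x$, where $\cL_x$ involves only a box $\Box_x$ of fixed size. Then
\[
\langle\iota H,\cL\iota F\rangle=N^{-2}\sum_x\ \sum_{I,I'\subset\Box_x}\ \sum_{O\cap\Box_x=\emptyset}\mathbb E[\sigma_{I'}\cL_x\sigma_I]\;\overline{H(I'\cup O)}\,F(I\cup O).
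\]
The sum of $\sigma_I$ over all $I\subset\Box_x$ with a given number of points in each lane depends only on the particle numbers in the box. It is therefore annihilated by $\cL_x$. So we may subtract from $F(I\cup O)$ its average over such $I$. What remains is bounded by nearest-neighbour differences of $F$ inside the box, and it vanishes for $I=\emptyset$.

Suppose first that $H$ and $F$ are homogeneous with $\deg H\ge\deg F$, so that $|I'|\ge|I|\ge1$. We apply Cauchy--Schwarz and Lemma~\ref{le:contact}.
\begin{itemize}
\item If $|I'|\ge3$, then $H$ is evaluated on tuples with two contacts. These terms are at most $\fm\|H\|_1\|F\|_1$.
\item If $|I'|=|I|=2$, then both $H$ and the differences of $F$ are evaluated at a contact. These terms are at most $\fm L^{-1/2}\|H\|_1\|F\|_1$.
\item If $|I|=1$ and $|I'|\in\{1,2\}$, extend the sum over $O$ to all tuples. The added terms have an extra contact. They are bounded as in the second case if $|I'|=1$, and as in the first if $|I'|=2$.
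\end{itemize}
The extended sums are the forms of a one-particle operator and of a splitting operator. Their symbols are the parts of degree $1$ and $2$ of $\cL$ applied to a plane wave. We have
\[
\cL_x\sum_y\phi(y)\cdot\sigma_y=\sum_i\partial_i\phi(x)\cdot\tau_xJ^i+O(|\nabla^2\phi|),
\]
so these symbols are
\[
\ii A(k)^{\mathsf T}+O(|k|^2)\qquad\text{and}\qquad2\ii G(p+q)+O\big(|p+q|(|p|+|q|)\big).
\]
Comparing the first symbol with that of $\cL^*$ shows that $A$ is symmetric. The first error is bounded by $CS$. The second, including the effect of the cutoff in $\cA_+$, has weight $O(1)$, and the proof of Lemma~\ref{le:weight} applies to it. This gives the terms $\cT+\cA_+$.

If $\deg H<\deg F$, apply the same argument to $\langle\cL^*\iota H,\iota F\rangle$, with the roles of the kernels exchanged. Only cases with $|I'|>|I|$ occur, and these did not use the support assumption. The main term is $\langle-\cA_+H,F\rangle$, as required.

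Finally, the part of $W_E$ of degree $2$ has the kernel $2Q_E+O(|E||k|)$, which differs from $W$ by $O(|E|)$ in $\|\cdot\|_{-1}$. The parts of higher degree are local, so they are controlled by $\|\chi_2H\|$.
\end{proof}

\begin{lemma}\label{le:coll}
Theorem~\ref{th:main} holds for the currents of mass and momentum in the four-velocity gas, with $A$ and $G$ compressed to $\cU$.
\end{lemma}

\begin{proof}
The collisions are reversible and add a Dirichlet form $\cE^c$ to $\cE$. Let $\cB'$ and $W'$ belong to the gas without collisions, and let $\Pi_\cU$ be the projection on kernels with values in tensor powers of $\cU$. The compressed coefficients give $\cB=\Pi_\cU\cB'\Pi_\cU$ and $W=\Pi_\cU W'$. We claim that
\begin{equation}\label{eq:coll}
\cE^c(\iota F)\le\fm\|F\|_1^2\quad\text{if }F=\Pi_\cU F,\qquad\qquad\|(1-\Pi_\cU)\bar h\|^2\le\fm\,\cE(h).
\end{equation}

For the first bound, expand $\iota F$ in the four variables at one site. Since $\sigma_v^2=1$, the terms of degree at most $2$ are functions of the mass and momentum at that site, so collisions do not change them. The other terms are controlled by $\|\chi_2F\|$.

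For the second, consider the difference of the indicators of the two colliding states at a site. It equals
\[
\tfrac18(\sigma_{e_1}+\sigma_{-e_1}-\sigma_{e_2}-\sigma_{-e_2})
\]
plus cubic terms, and this linear form spans $\cU^\perp$. Multiply $h$ by the difference and average over the variables at the site. The squared norms of the results, summed over sites and divided by $N^2$, give a constant multiple of $\cE^c(h)$. The cubic terms are controlled by $\|\chi_2\bar h\|$, with $m_0$ increased by $2$. This bounds the component of $\bar h$ in which a given factor lies in $\cU^\perp$, on tuples with distinct sites. The function $h^\circ$ of Lemma~\ref{le:ext} is constant on classes, and $\|\bar h-h^\circ\|^2\le\fm\,\cE(h)$. So the bound extends to all tuples, which proves \eqref{eq:coll}.

By the first bound and Cauchy--Schwarz, the collisions contribute at most $\fm\sqrt R\,\|F\|_1$ to \eqref{eq:var}, where $F=f$ or $F=g$. The exchanges are handled by Lemma~\ref{le:latt}. Since $\|\cB'F\|\le\fm\|F\|_1$ and $\|W'\|\lesssim|E|$, the second bound allows us to replace $\cB'F$ and $W'$ by $\cB F$ and $W$ in the pairings with $\bar h$ and $\bar h^*$. The proof in Section~\ref{se:main} now applies.
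\end{proof}

\begin{thebibliography}{vBKS85}
\small
\bibitem[ABK24]{ABK24} S.~Armstrong, A.~Bou-Rabee, T.~Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.
\bibitem[CET23]{CET23} G.~Cannizzaro, D.~Erhard, F.~Toninelli. The stationary AKPZ equation: logarithmic superdiffusivity. \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem[CHT22]{CHT22} G.~Cannizzaro, L.~Haunschmid-Sibitz, F.~Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. \emph{Ann. Probab.} 50 (2022).
\bibitem[CKM26]{CKM26} G.~Cannizzaro, T.~Klose, Q.~Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945.
\bibitem[CMT25]{CMT25} G.~Cannizzaro, Q.~Moulard, F.~Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344.
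\bibitem[DGH24]{DGH24} D.~De Gaspari, L.~Haunschmid-Sibitz. $(\log t)^{2/3}$-superdiffusivity for the 2d stochastic Burgers equation. \emph{Electron. J. Probab.} 29 (2024); arXiv:2404.07728.
\bibitem[DP78]{DP78} C.~De Dominicis, L.~Peliti. Field-theory renormalization and critical dynamics above $T_c$: helium, antiferromagnets, and liquid-gas systems. \emph{Phys. Rev. B} 18 (1978).
\bibitem[Kat76]{Kato} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1976.
\bibitem[KL99]{KL99} C.~Kipnis, C.~Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.
\bibitem[KLO12]{KLO12} T.~Komorowski, C.~Landim, S.~Olla. \emph{Fluctuations in Markov Processes}. Springer, 2012.
\bibitem[LQSY04]{LQSY04} C.~Landim, J.~Quastel, M.~Salmhofer, H.-T.~Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.} 244 (2004).
\bibitem[LRY05]{LRY05} C.~Landim, J.~Ram\'irez, H.-T.~Yau. Superdiffusivity of two dimensional lattice gas models. \emph{J. Stat. Phys.} 119 (2005).
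\bibitem[Mou26]{Mou26} Q.~Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.
\bibitem[PSSS15]{PSSS15} V.~Popkov, A.~Schadschneider, J.~Schmidt, G.~M.~Sch\"utz. Fibonacci family of dynamical universality classes. \emph{Proc. Natl. Acad. Sci. USA} 112 (2015).
\bibitem[QV08]{QV08} J.~Quastel, B.~Valk\'o. A note on the diffusivity of finite-range asymmetric exclusion processes on $\mathbb Z$. In \emph{In and Out of Equilibrium 2}, Birkh\"auser, 2008.
\bibitem[Spo14]{Spo14} H.~Spohn. Nonlinear fluctuating hydrodynamics for anharmonic chains. \emph{J. Stat. Phys.} 154 (2014).
\bibitem[TV12]{TV12} B.~T\'oth, B.~Valk\'o. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. \emph{J. Stat. Phys.} 147 (2012).
\bibitem[vBKS85]{vBKS85} H.~van Beijeren, R.~Kutner, H.~Spohn. Excess noise for driven diffusive systems. \emph{Phys. Rev. Lett.} 54 (1985).
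\bibitem[WAG71]{WAG71} T.~E.~Wainwright, B.~J.~Alder, D.~M.~Gass. Decay of time correlations in two dimensions. \emph{Phys. Rev. A} 4 (1971).
\bibitem[Yau04]{Yau04} H.-T.~Yau. $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process. \emph{Ann. of Math.} 159 (2004).
\end{thebibliography}

\end{document}
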